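\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\Ahom}{A_{\mathrm{hom}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}
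\title{The complexity of\\numerical stochastic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that numerical stochastic homogenization of a random diffusion problem with known law is possible in subpolynomial time. Let the uniformly elliptic coefficient be a local piecewise polynomial function of independent random variables, for example a random checkerboard. Then a deterministic algorithm computes the homogenized matrix, and the moments of linear functionals of the solution, to accuracy $\delta$ in
$\exp(C\lvert\log\delta\rvert^{1-1/d}\log\lvert\log\delta\rvert)$
operations. This is less than any power of $1/\delta$, whereas sampling costs $\delta^{-2}$. The contrast is arbitrary, and the correlation length $\varepsilon$ enters only through a factor $\lvert\log\varepsilon\rvert$. Under the exponential time hypothesis, the exponent $1-1/d$ cannot be lowered for this class of problems. The proof combines multilevel preconditioning, a supersymmetric representation of the resolvent, and geometric separators.
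\end{abstract}

\section{Introduction}

Consider the Dirichlet problem for
\begin{equation*}
 -\ddiv \A\nabla\uu=f
\end{equation*}
in the unit cube of $\R^d$, $d\ge2$, where $\A$ is random and has correlation length $\varepsilon$. Numerical stochastic homogenization extracts deterministic information from this equation, such as the homogenized matrix $\Ahom$, the mean $\E[\uu]$, or the variance of an output. We ask how many operations are needed to obtain this information with accuracy $\delta$.

Fischer, Gallistl, and Peterseim \cite{FGP} analyzed the method of \cite{GP}, which averages an upscaled operator on a mesh of width $H$. They bounded its root mean square error by $H+(\varepsilon/H)^{d/2}$ up to logarithms, treating the expectations that define the method as given. In practice such expectations are sampled. The central limit theorem then ties the accuracy $\delta$ to about $\delta^{-2}$ correlation cells, as it does for representative volumes \cite{GNO}. For lattice models, Mourrat \cite{Mourrat} computed $\Ahom$ in $O(\delta^{-2}\lvert\log\delta\rvert)$ operations. He also proved that $o(\delta^{-2})$ is impossible for algorithms that only see a realization of the medium. A continuum version of his method is given in \cite{HMS}.

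Mourrat's lower bound does not apply if the law of $\A$ is known, which is the case whenever the samples are generated on a computer. Variance reduction uses the law, but gains a constant factor \cite{LLM,Fischer}. Sparse polynomial methods \cite{CD} need a decay in the influence of the random variables, and a stationary medium has no such decay. Series expansions of $\Ahom$ converge geometrically \cite{GoldenPapanicolaou}, but their $n$th term is an iterated singular integral of an $n$-point correlation function. To our knowledge, no bound of order $o(\delta^{-2})$ has been available, even for the three-dimensional random checkerboard.

We prove that there is no algebraic barrier at all. For a class of media with finite range of dependence and arbitrary contrast, a deterministic algorithm computes $\widehat A$ with
\begin{equation}\label{e:intro}
 |\widehat A-\Ahom|\le\delta
 \qquad\text{in}\qquad
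 \exp\bigl(C\lvert\log\delta\rvert^{1-1/d}\log\lvert\log\delta\rvert\bigr)=\delta^{-o(1)}
\end{equation}
operations. The count includes the spatial discretization. With an additional factor $\lvert\log\varepsilon\rvert$, the same bound holds for the moments of linear functionals of $\uu$ at any given $\varepsilon$. The whole field $\E[\uu]$, which is the best deterministic approximation in the norm of \cite{FGP}, is obtained with error $O(H)$ in $H^{-d-o(1)}\lvert\log\varepsilon\rvert$ operations, whatever the ratio $\varepsilon/H$. Conversely, a smaller exponent than $1-1/d$ for this class of problems would refute the exponential time hypothesis.

The algorithm evaluates \emph{exactly} the moments of $n\approx\lvert\log\delta\rvert$ steps of a Richardson iteration with the multilevel preconditioner of \cite{BPX}. The supersymmetry method for disordered systems \cite{Efetov} turns this task into a sum over sets of $O(n)$ basis functions and random variables. Each such set can be cut by a hyperplane that meets only $O(n^{1-1/d})$ of its members, as in geometric separator theorems \cite{MTTV}. The idea of counting along sparsely crossed hyperplanes is taken from Zbarsky \cite{Zbarsky}, who enumerates self-avoiding walks with the same exponent. Our way of avoiding multiple counting is a variant of Nederlof's efficient inclusion--exclusion \cite{Nederlof}. Those works concern patterns in a lattice or a planar graph. In homogenization the interactions decay only like $|x|^{-d}$, and the relevant lengths differ by factors that are exponential in $n$. The new step is to cut through all levels of the multigrid hierarchy at once. The cut avoids the much finer basis functions, and the coarser ones are merged into a bounded number of variables.

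The results are asymptotic. The constants are large, and we do not claim an advantage over sampling at engineering accuracies. Media with infinite range of dependence, which are allowed in \cite{FGP}, are not covered.

Section~\ref{s:model} describes the model problem and Section~\ref{s:method} the method. Section~\ref{s:analysis} lists the assumptions and then states and proves the main results.

\bigskip
We write $\|\cdot\|$ for the $L^2(D)$ norm, $a\lesssim b$ for $a\le Cb$, and $a\approx b$ for two-sided bounds. The positive constants $c,C$ depend only on $d$ and on the numbers $r,\lambda,\Lambda$ introduced below. A \emph{box} is a product of nonempty bounded open intervals.

\section{Model problem}\label{s:model}

Let $D=(0,1)^d$ with $d\ge2$, let $V=H^1_0(D)$, and let $\varepsilon=2^{-m}$ with an integer $m\ge0$. Let $(\omega_z)_{z\in\Z^d}$ be independent, identically distributed, bounded real random variables. Fix integers $r,K\ge1$ and $\nu\ge0$, and divide $[0,1)^d$ into $N=2^{\nu d}$ congruent cubes, called voxels. For each voxel $T$, let $\Xi_T$ be a polynomial with values in the symmetric $d\times d$ matrices and of degree at most $K$ in each variable. The coefficient is
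\begin{equation}\label{e:coefficient}
 \A(\varepsilon(z+y))=\Xi_T\bigl(y,(\omega_{z+h})_{|h|_\infty\le r}\bigr)
 \qquad(z\in\Z^d,\ y\in T).
\end{equation}
It is assumed to be uniformly elliptic. Examples are given in Subsection~\ref{ss:assumptions}.

Let $\T_H$ be the partition of $D$ into cubes of side $H\in\{1,\frac12,\frac14,\dots\}$. The data are a vector $e\in\R^d$ and two functions $f,g$ that are, on each element of $\T_H$, polynomials of degree at most $K$ in each variable. Put
\begin{equation*}
 F(v)=\int_D(fv+\A e\cdot\nabla v)\,dx,\qquad
 G(v)=\int_D(gv+\A e\cdot\nabla v)\,dx .
\end{equation*}
For each realization, the solution $\uu\in V$ and the output $Q$ are defined by
\begin{equation}\label{e:weak}
 \int_D\A\nabla\uu\cdot\nabla v\,dx=F(v)\quad\text{for all }v\in V,
 \qquad Q=G(\uu).
\end{equation}
For $e=0$ this is the problem of the introduction, with $Q=\int_Dg\uu\,dx$. For $f=g=0$ it is the cell problem, and
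\begin{equation}\label{e:cell}
 \int_De\cdot\A e\,dx-Q
 =\min_{v\in V}\int_D(e+\nabla v)\cdot\A(e+\nabla v)\,dx
 =:e\cdot\mathbf a_{1/\varepsilon}\,e .
\end{equation}
This formula defines a symmetric matrix $\mathbf a_L$ for every integer $L=1/\varepsilon$. The homogenized matrix is $\Ahom=\lim_{L\to\infty}\E[\mathbf a_L]$.

\section{Numerical stochastic homogenization method}\label{s:method}

The method approximates $\E[Q^p]$ for a given integer $p\ge1$. It has a step size $\tau>0$ and integer parameters $J$, $n\ge2p$, $b\ge2$, and $\sigma\ge1$, which are chosen in Subsection~\ref{sss:conclusion}. We always require $2^{-J}\le\min\{H,2^{-m-\nu-1}\}$.

\subsection{Finite element notation}

For $1\le j\le J$, let $V_j\subset V$ be the space of continuous piecewise multilinear functions on the grid of width $2^{-j}$. Its nodal basis functions, multiplied by $2^{\lfloor j(d-2)/2\rfloor}$, are denoted by $\psi_\alpha$, $\alpha\in\cH_j$. Let $\cH_0=\emptyset$, and let $\cH$ be the disjoint union of the $\cH_j$. For $\alpha,\beta\in\cH$ set
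\begin{equation*}
 M_{\alpha\beta}=\int_D\nabla\psi_\alpha\cdot\A\nabla\psi_\beta\,dx,\qquad
 \mathsf F_\alpha=F(\psi_\alpha),\qquad \mathsf G_\alpha=G(\psi_\alpha).
\end{equation*}
These very large arrays are used in the analysis and are never formed.

Basis functions and random variables are treated alike and called \emph{nodes}. Each node $v$ has a level $j(v)$ and a box $D_v\subseteq D$.
\begin{itemize}
\item A \emph{hat} is an index $\alpha\in\cH_j$. Its level is $j$, and $D_\alpha$ is the interior of the support of $\psi_\alpha$.
\item A \emph{site} is a point $z\in\Z^d$ such that $D_z:=D\cap\varepsilon(z+(-r,r+1)^d)$ is nonempty. Its level is $m+1$.
\end{itemize}
We say that $v$ \emph{meets} a set if $D_v$ does. With $\kappa=4r+2$, the nodes have two elementary properties.
\begin{itemize}
\item[(N1)] The side lengths of $D_v$ lie between $2\cdot2^{-j(v)}$ and $\kappa2^{-j(v)}$.
\item[(N2)] A box with sides at most $2^{-j}$ is met by at most $C(1+2^{(i-j)d})$ nodes of level $i$.
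\end{itemize}
Finally, let $\cK_j$ consist of the hats in $\cH_j$ and, if $j>m$, of all sites. These nodes will represent everything of level at most $j$.

\subsection{A generating polynomial}\label{ss:algebra}

A site $z$ carries one indeterminate, again called $\omega_z$. A hat $\alpha$ carries four indeterminates $\phi_\alpha,\bar\phi_\alpha,\eta_\alpha,\bar\eta_\alpha$. There are two further indeterminates $s,t$. All $\eta_\alpha,\bar\eta_\alpha$ anticommute with one another and have square zero. All other pairs of indeterminates commute. We compute with real polynomials in these variables and \emph{discard all monomials of total degree greater than $n$ in $(s,t)$}.

Let $\Phi=\sum_{\alpha\in\cH}\phi_\alpha\psi_\alpha$, and define $\bar\Phi,\Theta,\bar\Theta$ in the same way from $\bar\phi,\eta,\bar\eta$. For a box $U\subseteq D$ put
\begin{equation*}
 \cL_U=t\int_U\bigl(\nabla\bar\Phi\cdot\A\nabla\Phi+\nabla\bar\Theta\cdot\A\nabla\Theta\bigr)\,dx
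 +s\int_U\bigl(f\bar\Phi+g\Phi+\A e\cdot\nabla(\Phi+\bar\Phi)\bigr)\,dx .
\end{equation*}
For a set $S$ of nodes, let $E_U[S]$ be the polynomial $\exp\cL_U=\sum_{k\le n}\cL_U^k/k!$ with the variables of all nodes outside $S$ set to zero. It depends only on those nodes of $S$ that meet $U$. The polynomials $\cL_U$ are even in the anticommuting variables, so they commute. Hence
\begin{equation}\label{e:product}
 E_U[S]=E_{U'}[S]\,E_{U''}[S]
 \quad\text{if a hyperplane splits $U$ into boxes $U'$ and $U''$.}
\end{equation}
Each monomial of $\cL_U$ involves at most $c_0:=2+(2r+1)^d$ nodes. Thus each monomial of $E_U[S]$ involves at most $c_0n$ nodes.

For each node $v$ we define a linear operator $\cE_v$ that eliminates its variables. If $Y$ does not contain the variables of the node in question, then
\begin{equation*}
 \cE_z(\omega_z^aY)=\E[\omega_0^a]\,Y,\qquad
 \cE_\alpha(\phi_\alpha^a\bar\phi_\alpha^{a'}\xi Y)=a!\,\delta_{aa'}Y\cdot
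 \begin{cases}1,&\xi=1,\\0,&\xi\in\{\eta_\alpha,\bar\eta_\alpha\},\\-1,&\xi=\bar\eta_\alpha\eta_\alpha.\end{cases}
\end{equation*}
Let $\cC_vX=\cE_vX-X|_{v=0}$, where $X|_{v=0}$ results from setting the variables of $v$ to zero. Operators of different nodes commute, and factors without variables of $v$ can be pulled out of $\cE_v$ and $\cC_v$. We write $\cE_S=\prod_{v\in S}\cE_v$ and $\cC_S=\prod_{v\in S}\cC_v$. For disjoint sets $B,I$ of nodes, expanding the product gives
\begin{equation}\label{e:expansion}
 \cE_IE_U[B\cup I]=\sum_{S\subseteq I}\cC_SE_U[B\cup S].
\end{equation}
Since $\cC_v$ annihilates every monomial that does not involve $v$, \emph{all terms with $|S|>c_0n$ vanish}.

\subsection{The algorithm}\label{ss:algorithm}

The \emph{level} of a box $U\subseteq D$ is the largest $j\le J$ such that all its sides are at most $2^{-j}$. A box of level $j$ is \emph{admissible} if its corners lie in $2^{-j-b}\Z^d$. Its interior nodes form the set $I(U)=\{v:D_v\subseteq U\}$. By (N1) they all have level greater than $j$.

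\begin{definition}[light sets and interfaces]
A set of nodes is \emph{$j$-light} at a hyperplane $\pi$ if at most $\sigma$ of its nodes of level greater than $j$ meet $\pi$, and none of these has level greater than $j+b$.

Let $U$ be admissible of level $j$. An \emph{interface} of $U$ is a set $B$ of nodes that have level greater than $j$, meet $U$, and do not belong to $I(U)$, such that $B$ is $j$-light at each of the $2d$ hyperplanes containing a face of $U$.
\end{definition}

Each node of an interface meets one of these hyperplanes. An interface therefore has at most $2d\sigma$ nodes, all of level at most $j+b$. For admissible boxes $U$ of level $j$ and their interfaces $B$, the algorithm computes the polynomials
\begin{equation}\label{e:Z}
 Z_U(B):=\cE_{I(U)}E_U[\cK_j\cup B\cup I(U)].
\end{equation}
It proceeds by decreasing level and, within a level, by increasing volume. Results are reused for translated boxes as described in Lemma~\ref{l:cost}.

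\medskip\noindent\emph{Step 1 (finest level).}
If $j=J$, then $B=I(U)=\emptyset$, and $Z_U(\emptyset)=E_U[\cK_J]$ is computed by integrating polynomials.

\medskip\noindent\emph{Step 2 (sweep).}
Let $j<J$ and fix $B$. A longest side of $U$, say in direction $x_1$, is longer than $2^{-j-1}$. Let $\pi_0,\dots,\pi_{q+1}$ be the hyperplanes $\{x_1=\text{const}\in2^{-j-b}\Z\}$ that intersect $\overline U$, in increasing order. Then $2^{b-1}\le q<2^b$. For $i<k$, the part $U_{ik}$ of $U$ between $\pi_i$ and $\pi_k$ is an admissible box of level at least $j$. Put
\begin{equation*}
 \Gamma_k=\{v\in I(U):v\text{ meets }\pi_k\},\qquad
 \cX_k=\{X\subseteq\Gamma_k:B\cup X\text{ is $j$-light at }\pi_k\}.
\end{equation*}
Note that $\cX_0=\cX_{q+1}=\{\emptyset\}$. For $X'\subseteq\Gamma_i$ and $X\subseteq\Gamma_k$ write $X'\sim X$ if $X'\cap\Gamma_k=X\cap\Gamma_i$. For $X'\in\cX_i$ and $X\in\cX_k$ with $X'\sim X$, let
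\begin{equation}\label{e:P}
 P_{ik}(X',X):=\cE_{I(U_{ik})}E_{U_{ik}}[\cK_j\cup B\cup X'\cup X\cup I(U_{ik})].
\end{equation}
If $U_{ik}\ne U$, this polynomial is obtained from an earlier result by the substitution in Lemma~\ref{l:prolongation}. For $k=1,\dots,q$ and $X\in\cX_k$ compute
\begin{equation}\label{e:Y}
 Y_k(X):=P_{0k}(\emptyset,X)
 -\sum_{i=1}^{k-1}\ \sum_{X'\in\cX_i,\,X'\sim X}\cC_{X'\setminus X}\bigl(Y_i(X')P_{ik}(X',X)\bigr).
\end{equation}
Then evaluate the identity
\begin{equation}\label{e:recursion}
 Z_U(B)=\sum_{i=1}^{q}\sum_{X'\in\cX_i}\cC_{X'}\bigl(Y_i(X')P_{i,q+1}(X',\emptyset)\bigr),
\end{equation}
which is proved in Proposition~\ref{p:exact}.

\medskip\noindent\emph{Step 3 (output).}
The box $D$ has level $0$ and all nodes are interior to it, so $Z_D(\emptyset)$ is a polynomial in $s,t$. Let $w_k$ be $p!$ times its coefficient of $s^{2p}t^k$. Return
\begin{equation}\label{e:output}
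 \widehat Q_p:=\sum_{k=0}^{n-2p}(-1)^k\tau^{p+k}\binom{n-p}{p+k}w_k .
\end{equation}

\section{Error and complexity analysis}\label{s:analysis}

\subsection{Key assumptions}\label{ss:assumptions}

Besides the form \eqref{e:coefficient} of the coefficient, we assume the following.
\begin{itemize}
\item[(A1)] There are $0<\lambda\le\Lambda$ such that almost surely all eigenvalues of $\A(x)$ lie in $[\lambda,\Lambda]$ for all $x$. The data satisfy $\|f\|,\|g\|,|e|\le1$.
\item[(A2)] The law is known. The algorithm can read $e$, the coefficients of $\Xi_T$, $f$, and $g$, and the moments $\E[\omega_0^a]$.
\end{itemize}
An \emph{operation} is an arithmetic operation on real numbers or integer indices, a comparison, or a memory access. Remark~\ref{r:bits} deals with bit complexity.

If $\omega_0$ takes at most $K+1$ values, every function of $(\omega_{z+h})_{|h|_\infty\le r}$ is a polynomial of the required degree, by Lagrange interpolation. The class therefore contains all voxel models generated by a local rule from independent letters of a finite alphabet. Random checkerboards and overlapping voxelized inclusions at Bernoulli sites are examples.

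\begin{remark}
Another example is $\A(x)=\xi(\sum_z\omega_z\chi(x/\varepsilon-z))$ with a cardinal tensor-product B-spline $\chi$ and a polynomial $\xi$. Suppose instead that $\xi$ is real analytic and uniformly elliptic on a compact interval containing the range of its argument. Chebyshev interpolation of degree $O(\lvert\log\delta\rvert)$ then changes $\A$, and hence $Q$ and $\Ahom$, by $O(\delta)$. Only $\log K$ enters the exponents below, so \eqref{e:intro} holds for these fields too.
\end{remark}

\subsection{Review of known estimates}

Three published results enter the upper bound. The first is the optimality of the multilevel preconditioner of \cite{BPX}; see \cite{Oswald,GriebelOswald}. Uniformly in $J$,
\begin{equation}\label{e:BPX}
 \|\nabla v\|^2\approx\min\Bigl\{\sum_{\alpha\in\cH}c_\alpha^2:\ v=\sum_{\alpha\in\cH}c_\alpha\psi_\alpha\Bigr\}
 \qquad\text{for all }v\in V_J .
\end{equation}

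The second is Meyers' estimate \cite{Meyers}, which holds up to the boundary of a cube by reflection. There is $\theta=\theta(d,\lambda,\Lambda)\in(0,\frac12)$ such that the solution of \eqref{e:weak} satisfies
\begin{equation}\label{e:meyers}
 \|\nabla\uu\|_{L^{2/(1-2\theta)}(D)}\lesssim\|f\|+|e| .
\end{equation}

The third is needed only for $\Ahom$. There is $c>0$ such that
\begin{equation}\label{e:rate}
 |\E[\mathbf a_L]-\Ahom|\lesssim L^{-c}.
\end{equation}
For $L=R3^k$, with a fixed even integer $R$ above the range of dependence, this follows from \cite[Theorem~2.4]{AKM}. That theorem applies to all symmetric, uniformly elliptic, lattice-stationary fields with finite range of dependence. Other $L$ are covered, with a smaller $c$, by the subadditivity inequality $\E[\mathbf a_L]\le\E[\mathbf a_{L'}]+C(L'/L)I$ for $L'\le L$.

\subsection{Main results}

\begin{theorem}[subpolynomial complexity]\label{t:main}
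Assume (A1)--(A2). Let $p\ge1$ be an integer, let $0<\delta\le\frac12$, and put $\ell=p+\lceil\log_2(1/\delta)\rceil$. For suitable parameters, the algorithm of Section~\ref{s:method} returns a number with
\begin{equation*}
 |\widehat Q_p-\E[Q^p]|\le\delta
\end{equation*}
after at most
\begin{equation}\label{e:cost}
 NH^{-d}\log_2\Bigl(\frac{2N}{\varepsilon H}\Bigr)\exp\bigl(C\ell^{1-1/d}\log(K\ell)\bigr)
\end{equation}
operations. The constant $C$ depends only on $d,r,\lambda,\Lambda$.
\end{theorem}

For a fixed medium, $N$ and $K$ are constants. For polynomial data one can take $H=1$.

\begin{corollary}[homogenized matrix]\label{c:hom}
Under (A1)--(A2), for every integer $\ell\ge2$ the matrix $\Ahom$ can be computed with error at most $2^{-\ell}$ in $N\log_2(2N)\exp(C\ell^{1-1/d}\log(K\ell))$ operations.
\end{corollary}

\begin{corollary}[best deterministic approximation]\label{c:mean}
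Fix a medium satisfying (A1)--(A2). Let $e=0$, $H\le\frac12$, and let $f\in L^2(D)$ be arbitrary. From the averages of $f$ on $\T_H$ one can compute, in $H^{-d-o(1)}\log_2(2/\varepsilon)$ operations, a piecewise constant function $u_H$ with $\|\E[\uu]-u_H\|\lesssim H\|f\|$. Here $o(1)\to0$ as $H\to0$, uniformly in $\varepsilon$. In particular,
\begin{equation*}
 \E\bigl[\|\uu-u_H\|^2\bigr]\le\min_{v\in L^2(D)}\E\bigl[\|\uu-v\|^2\bigr]+CH^2\|f\|^2 .
\end{equation*}
\end{corollary}

The exponential time hypothesis (ETH) asserts that, for some $c>0$, no algorithm decides 3-SAT with $n_0$ variables in time $O(2^{cn_0})$. By \cite{IPZ}, it implies that 3-SAT with $m_0$ clauses cannot be decided in time $2^{o(m_0)}$.

\begin{theorem}[optimality of the exponent]\label{t:lower}
Let $d\ge2$ and $0<\gamma<1-1/d$. Consider the instances with $N=H=r=p=1$, $f=g=1$, and $e=0$ in which $\omega_0$ is uniform on $K$ letters and $\A$ is scalar, constant on each cell, and given by a table of rational numbers in $[\frac12,2]$. Suppose that a Turing machine computes $\E[\int_D\uu\,dx]$ with error at most $2^{-\ell}$ in time $\exp(O(\ell^\gamma))$ whenever $K$, $1/\varepsilon$, and the bit lengths of the table entries are at most $\ell$. Then ETH is false.
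\end{theorem}

Theorem~\ref{t:main} and Remark~\ref{r:bits} solve these instances in time $\exp(O(\ell^{1-1/d}\log\ell))$. The law is part of the input in Theorem~\ref{t:lower}. It does not rule out a faster method for $\Ahom$ or for one particular medium.

\subsection{Proof of the upper bound}

We first estimate the error of \eqref{e:output}. Then we show that the recursion is exact and count its operations.

\subsubsection{Error of the output formula}

\begin{lemma}\label{l:wick}
Let $W(t)=\mathsf G^{\top}(I-tM)^{-1}\mathsf F$. Then $Z_D(\emptyset)=\E[\exp(s^2W(t))]$ as power series up to total degree $n$. In particular, for $k\le n-2p$, the number $w_k$ is the coefficient of $t^k$ in $\E[W(t)^p]$.
\end{lemma}

\begin{proof}
Fix real values of the $\omega_z$. We have
\begin{equation*}
 \exp\cL_D=\exp\bigl(t\bar\phi^\top M\phi+s\mathsf F^\top\bar\phi+s\mathsf G^\top\phi\bigr)\,
 \prod_{\alpha\in\cH}\bigl(1+t\bar\eta_\alpha(M\eta)_\alpha\bigr),
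\end{equation*}
and $\cE_\cH$ acts on the two factors separately. The numbers $a!\delta_{aa'}$ are the moments of a standard complex Gaussian variable. For small $t$, Gaussian integration of the first factor gives $\det(I-tM)^{-1}\exp(s^2W(t))$.

In the second factor only the monomials $\prod_{\alpha\in S}\bar\eta_\alpha\eta_\alpha$ with $S\subseteq\cH$ contribute. Their coefficients are the principal minors $\det(tM_{SS})$. So this factor gives $\sum_S(-t)^{|S|}\det M_{SS}=\det(I-tM)$, and the determinants cancel.

The Taylor coefficients of the result are polynomials in the $\omega_z$. By independence, the operators $\cE_z$ together take their expectation.
\end{proof}

\begin{lemma}\label{l:error}
There is a rational $\tau=\tau(d,\Lambda)>0$ such that
\begin{equation*}
 |\widehat Q_p-\E[Q^p]|\le C^p\bigl((K^22^{m+\nu-J})^\theta+\exp(-cn)\bigr).
\end{equation*}
\end{lemma}

\begin{proof}
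Fix a realization. Let $\uu_J\in V_J$ be the Galerkin approximation of $\uu$, and let $Q_J=G(\uu_J)$. Then $|Q|,|Q_J|\lesssim1$.

\emph{Discretization.} Put $\mathbf h=\A e$. Extend all fields to $2\Z^d$-periodic ones by reflection across the faces of $D$. The functions $\uu$ and $f$ are reflected oddly. The fields $\A$ and $\mathbf h$ become $O\A O$ and $-O\mathbf h$, where $O$ is the matrix of the reflection. Then $-\ddiv\A\nabla\uu=f-\ddiv\mathbf h$ on the torus.

Let $\varrho=K^22^{m+\nu}$. Markov's inequality for polynomials gives $|\nabla\A|\lesssim\varrho$ inside each scaled voxel. Using boundedness near the faces of the voxels, we get $\|\A(\cdot+y)-\A\|_{L^1}\lesssim\varrho|y|$. Hence $\|\A(\cdot+y)-\A\|_{L^{1/\theta}}\lesssim(\varrho|y|)^\theta$, and the same holds for $\mathbf h$. Test the equation for $\uu(\cdot+y)-\uu$ with this difference. H\"older's inequality and \eqref{e:meyers} yield, for $|y|\le1$,
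\begin{equation*}
 \|\nabla\uu(\cdot+y)-\nabla\uu\|_{L^2}\lesssim|y|+(\varrho|y|)^\theta\lesssim(\varrho|y|)^\theta .
\end{equation*}
Let $\tilde u$ be a radial mollification of $\uu$ at scale $2^{-J}$. It is odd across the faces, so $\tilde u\in V\cap H^2(D)$. The last estimate implies $\|\nabla(\uu-\tilde u)\|+2^{-J}\|D^2\tilde u\|\lesssim(\varrho2^{-J})^\theta$. C\'ea's lemma and the standard approximation of $\tilde u$ in $V_J$ give $|Q-Q_J|\lesssim(\varrho2^{-J})^\theta$. Therefore $|Q^p-Q_J^p|\le C^p(\varrho2^{-J})^\theta$.

\emph{Iteration.} Let $\mathcal V\subseteq\R^\cH$ be the orthogonal complement of the kernel of $c\mapsto\sum c_\alpha\psi_\alpha$. It contains $\mathsf F$ and $\mathsf G$ and is invariant under $M$. By \eqref{e:BPX}, we have $|\mathsf F|,|\mathsf G|\lesssim1$, and the spectrum of $M|_{\mathcal V}$ lies in $[c,C]$. Choose $\tau$ such that $\tau M\le I$. Then
\begin{equation*}
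 R(z)=\tau\,\mathsf G^\top\bigl(I-z(I-\tau M)|_{\mathcal V}\bigr)^{-1}\mathsf F
\end{equation*}
is holomorphic and bounded by $C$ on a disc $|z|\le1+c$, and $R(1)=Q_J$. By Cauchy's estimates, the sum of the Taylor coefficients of $R^p$ up to degree $n-2p$ differs from $Q_J^p$ by at most $C^p\exp(-cn)$. Near $z=0$,
\begin{equation*}
 R(z)=\frac{\tau}{1-z}\,W\Bigl(\frac{-\tau z}{1-z}\Bigr).
\end{equation*}
The Taylor coefficients of $z^k(1-z)^{-p-k}$ up to degree $n-2p$ add up to $\binom{n-p}{p+k}$. By Lemma~\ref{l:wick}, the expectation of the truncated sum is therefore $\widehat Q_p$.
\end{proof}

\subsubsection{Separators and exactness of the recursion}

In this subsection $U$, $j<J$, and $B$ are as in Step~2.

\begin{lemma}[multilevel separator]\label{l:separator}
There are choices $\sigma\approx n^{1-1/d}$ and $2^b\approx n$, depending only on $n,d,r$, with the following property. Every set of at most $c_0n+2d\sigma$ nodes that meet $U$ is $j$-light at one of $\pi_1,\dots,\pi_q$.
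\end{lemma}

\begin{proof}
Consider a set of at most $n'$ nodes meeting $U$, and let $b$ be the least integer with $2^b\ge4(\kappa+1)n'$. By (N1), a node of level $j+i$ meets at most $\kappa2^{b-i}+1$ of the hyperplanes. The nodes with $i>b$ thus meet at most $(\kappa+1)n'\le2^{b-2}$ hyperplanes in total. Discard these hyperplanes. At least $2^{b-2}$ remain, because $q\ge2^{b-1}$.

By (N2), the number of incidences between hyperplanes and nodes with $1\le i\le b$ is at most
\begin{equation*}
 C\sum_{i=1}^b2^{b-i}\min\{2^{id},n'\}\lesssim2^b(n')^{1-1/d}.
\end{equation*}
Here we split the sum at $2^{id}\approx n'$ and used $d\ge2$. So one of the remaining hyperplanes meets at most $C_1(n')^{1-1/d}$ of these nodes, where $C_1=C_1(d,r)$.

Now take $n'=C_2n$ and $\sigma=\lceil C_1(n')^{1-1/d}\rceil$. If $C_2=C_2(d,r)$ is large enough, then $c_0n+2d\sigma\le n'$ for all $n\ge1$.
\end{proof}

From now on $\sigma$ and $b$ are chosen in this way.

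\begin{lemma}[prolongation]\label{l:prolongation}
Let $i<k$, $X'\in\cX_i$, $X\in\cX_k$, and $X'\sim X$. Let $j'$ be the level of $U'=U_{ik}$, and put
\begin{align*}
 B'&=\{v\in B\cup X'\cup X:\ j(v)>j',\ v\text{ meets }U'\},\\
 S'&=\cK_j\cup\{v\in B\cup X'\cup X:\ j(v)\le j'\}.
\end{align*}
Then $B'$ is an interface of $U'$. For each hat $\alpha\in S'$ write $\psi_\alpha=\sum_{\beta\in\cH_{j'}}c_{\beta\alpha}\psi_\beta$. The polynomial $P_{ik}(X',X)$ results from $Z_{U'}(B')$ by the substitution
\begin{equation*}
 \phi_\beta\mapsto\sum_{\alpha\in S'\cap\cH}c_{\beta\alpha}\phi_\alpha\quad(\beta\in\cH_{j'}),
 \qquad
 \omega_z\mapsto0\quad(z\text{ a site in }\cK_{j'}\setminus S'),
\end{equation*}
where $\bar\phi_\beta,\eta_\beta,\bar\eta_\beta$ are treated like $\phi_\beta$.
\end{lemma}

\begin{proof}
No node of $B$ lies in $I(U)$, and each node of $X'\cup X$ meets $\pi_i$ or $\pi_k$. Hence $B'$ is disjoint from $I(U')$. Since $X'\sim X$, the nodes of $B'$ that meet $\pi_i$ lie in $B\cup X'$, and those that meet $\pi_k$ lie in $B\cup X$. The other face hyperplanes of $U'$ are face hyperplanes of $U$, and no node of $I(U)$ meets them. So $B'$ is $j$-light at all face hyperplanes of $U'$. Because $j'\ge j$, it is also $j'$-light there.

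The substitution is an algebra homomorphism. It maps $\sum_{\beta\in\cH_{j'}}\phi_\beta\psi_\beta$ to $\sum_{\alpha\in S'\cap\cH}\phi_\alpha\psi_\alpha$, and likewise for the other three fields. Every site in $S'$ belongs to $\cK_{j'}$. Thus it maps $E_{U'}[\cK_{j'}\cup B'\cup I(U')]$ to
\begin{equation*}
 E_{U'}[S'\cup B'\cup I(U')]=E_{U'}[\cK_j\cup B\cup X'\cup X\cup I(U')].
\end{equation*}
It involves only nodes of level at most $j'$, so it commutes with $\cE_{I(U')}$.
\end{proof}

\begin{proposition}\label{p:exact}
The polynomials defined by \eqref{e:Y} satisfy \eqref{e:recursion}.
\end{proposition}

\begin{proof}
Abbreviate $I_{ik}=I(U_{ik})$ and $E_{ik}[S]=E_{U_{ik}}[\cK_j\cup B\cup S]$, and let ``light'' mean $j$-light. Let $1\le k\le q+1$ and $X\in\cX_k$. By \eqref{e:expansion},
\begin{equation}\label{e:Psum}
 P_{0k}(\emptyset,X)=\sum_{S\subseteq I_{0k}}\cC_SE_{0k}[X\cup S].
\end{equation}
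Let $\tilde Y_k(X)$ be the part of this sum in which $B\cup X\cup S$ is light at none of $\pi_1,\dots,\pi_{k-1}$. We sort the other terms by the first $i\in\{1,\dots,k-1\}$ such that $B\cup X\cup S$ is light at $\pi_i$.

Fix $i$. The set $I_{0k}$ is the disjoint union of $I_{0i}$, $\Gamma_i\setminus\Gamma_k$, and $I_{ik}$. Split $S=S_-\cup S_0\cup S_+$ accordingly, and put $X'=S_0\cup(X\cap\Gamma_i)$. The map $S_0\mapsto X'$ is a bijection onto the sets $X'\subseteq\Gamma_i$ with $X'\sim X$. Its inverse is $S_0=X'\setminus X$. The set $B\cup X\cup S$ is light at $\pi_i$ if and only if $X'\in\cX_i$.

No node of $S_+$ reaches to the left of $\pi_i$. A node of $X$ that does so meets $\pi_i$, and thus belongs to $X'$. This has two consequences. First, for $h<i$, the set $B\cup X\cup S$ is light at $\pi_h$ if and only if $B\cup X'\cup S_-$ is. Second, $E_{0i}[X\cup S]=E_{0i}[X'\cup S_-]$. Since no node of $S_-$ meets $U_{ik}$, the product rule \eqref{e:product} gives
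\begin{equation*}
 \cC_SE_{0k}[X\cup S]
 =\cC_{X'\setminus X}\Bigl(\cC_{S_-}E_{0i}[X'\cup S_-]\cdot\cC_{S_+}E_{ik}[X'\cup X\cup S_+]\Bigr).
\end{equation*}
For given $X'\in\cX_i$, the index $i$ is the first light one exactly when $S_-$ occurs in the sum $\tilde Y_i(X')$. The set $S_+\subseteq I_{ik}$ is unrestricted. Summation over $S_-$ and $S_+$, with \eqref{e:expansion} for the latter, yields
\begin{equation}\label{e:renewal}
 P_{0k}(\emptyset,X)=\tilde Y_k(X)
 +\sum_{i=1}^{k-1}\ \sum_{X'\in\cX_i,\,X'\sim X}\cC_{X'\setminus X}\bigl(\tilde Y_i(X')P_{ik}(X',X)\bigr).
\end{equation}
Comparison with \eqref{e:Y} shows by induction that $\tilde Y_k=Y_k$ for $k\le q$.

For $k=q+1$ the left side of \eqref{e:renewal} is $Z_U(B)$. Every nonzero term of \eqref{e:Psum} has $|B\cup S|\le c_0n+2d\sigma$. By Lemma~\ref{l:separator}, $B\cup S$ is then light at one of $\pi_1,\dots,\pi_q$. Hence $\tilde Y_{q+1}(\emptyset)=0$, and \eqref{e:renewal} becomes \eqref{e:recursion}.
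\end{proof}

\subsubsection{Operation count}

\begin{lemma}\label{l:cost}
The number $\widehat Q_p$ can be computed in $NH^{-d}J(Kn)^{C\sigma}$ operations.
\end{lemma}

\begin{proof}
\emph{Translations.} Adjoin $2d$ commuting indeterminates, forming two vectors $\zeta$ and $\zeta'$. In $\cL_U$, replace $\Xi_T(y,\cdot)$ by $\Xi_T(y+\zeta,\cdot)$, and replace $x$ by $x+\zeta'$ in the polynomial pieces of $f$ and $g$. The voxels and the mesh stay fixed. Lemma~\ref{l:prolongation} and Proposition~\ref{p:exact} are algebraic and remain valid. At the end we set $\zeta=\zeta'=0$.

The \emph{anchor} of an admissible box of level $j$ is its lower corner, rounded down to $2^{-j}\Z^d$. At most $C2^{2db}\lesssim n^{2d}$ boxes of level $j$ share an anchor. For an anchor $x$, let $\Delta(x_i)$ be the closed interval with center $x_i$ and radius $(\kappa+2)2^{-j}$. Two anchors $x,x'$ have the same \emph{type} if both of the following hold for each coordinate $i$.
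\begin{itemize}
\item[(i)] Either $x_i=x_i'$, or $\Delta(x_i)$ and $\Delta(x_i')$ lie in the same open interval of the grid $H\Z$.
\item[(ii)] Either $x_i-x_i'\in\varepsilon\Z$, or $\Delta(x_i)$ and $\Delta(x_i')$ lie, modulo $\varepsilon$, in the same open interval of the grid $\varepsilon2^{-\nu}\Z$.
\end{itemize}
These are equivalence relations. Each interval of either grid contains only boundedly many points of $2^{-j}\Z$ whose $\Delta$ reaches one of its ends. Hence (i) has $O(H^{-1})$ classes and (ii) has $O(2^\nu)$ classes. There are thus $O(NH^{-d})$ types per level, and the type of an anchor is found by integer arithmetic.

Let $x,x'$ have the same type, let $U$ have anchor $x$, and put $U'=U+x'-x$. Define $k\in\Z^d$ by $k_i=\lfloor x_i'/\varepsilon\rfloor-\lfloor x_i/\varepsilon\rfloor$. Relabel the nodes meeting $U$ by shifting hats of level at least $j$ by $x'-x$ and sites by $k$. By (i), in the directions in which $U$ moves, the nodes of level at least $j$ stay away from $\partial D$. If $j\le m$, then $x'-x=\varepsilon k$. If $j>m$, all sites belong to $\cK_j$. In both cases the relabeling maps the interior nodes and interfaces of $U$ onto those of $U'$.

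By (i), corresponding points of $U$ and $U'$ lie in the same element of $\T_H$. By (ii), they lie in the same voxel of two cells that differ by $k$. So $Z_{U'}$ results from $Z_U$ by the relabeling and the shifts
\begin{equation*}
 \zeta\mapsto\zeta+(x'-x)/\varepsilon-k,\qquad \zeta'\mapsto\zeta'+x'-x .
\end{equation*}
It therefore suffices to treat one anchor of each type. This leaves $O(NH^{-d}Jn^{2d})$ boxes.

\emph{Cost of one box.} By (N2), at most $Cn^d$ nodes of levels $j+1,\dots,j+b$ meet $U$. Step~2 thus handles at most $n^{C\sigma}$ tuples $(B,i,k,X',X)$. Only boundedly many nodes of $\cK_j$ meet a box of level $j$. Each polynomial that occurs involves only such nodes, the at most $(2d+2)\sigma$ nodes of $B\cup X'\cup X$, and $s,t,\zeta,\zeta'$. It has $O(\sigma)$ variables and degree at most $Kn$ in each, hence at most $(Kn)^{C\sigma}$ coefficients. A product, an affine substitution, or an application of $\cC_{X'\setminus X}$ costs a fixed power of this number.

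A box of level $J$ meets at most $2^d$ scaled voxels and $2^d$ elements of $\T_H$. So Step~1 obeys the same bound, as does Step~3.
\end{proof}

\begin{remark}[bit complexity]\label{r:bits}
Suppose that the input numbers are fractions with a common denominator, and that the denominator and numerators have at most $\beta$ bits. The coefficients of all $\cL_U$ are integrals of polynomials over dyadic boxes. They have a common denominator and length polynomial in $\beta,J,K,n$. By \eqref{e:Z}, \eqref{e:P}, and $Y_k=\tilde Y_k$, every stored coefficient is a sum of at most $(2^JK)^{Cn}$ products. Each product consists of $O(n)$ such coefficients, moments, and factorials up to $n!$ or their inverses. Exact rational arithmetic therefore costs only a factor polynomial in $\beta,J,K,n$. In particular, for a voxel model with a finite alphabet and rational data, \eqref{e:intro} also bounds the running time on a Turing machine.
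\end{remark}

\subsubsection{The proofs of Theorem~\ref{t:main} and its corollaries}\label{sss:conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For a large integer constant $C_3$, take
\begin{equation*}
 n=C_3\ell,\qquad J=m+\nu+\log_2(1/H)+2\lceil\log_2K\rceil+C_3\ell .
\end{equation*}
Take $\tau$ from Lemma~\ref{l:error} and $\sigma,b$ from Lemma~\ref{l:separator}. By Lemma~\ref{l:prolongation} and Proposition~\ref{p:exact}, the algorithm computes the polynomials \eqref{e:Z} exactly. Lemma~\ref{l:error} bounds the error by $2^{-\ell}\le\delta$. Since $\sigma\approx\ell^{1-1/d}$, Lemma~\ref{l:cost} gives \eqref{e:cost}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:hom}]
By \eqref{e:rate}, there is $m\approx\ell$ with $|\E[\mathbf a_{2^m}]-\Ahom|\le2^{-\ell-1}$. The expectation of the first integral in \eqref{e:cell} is obtained from the moments in $N(2K)^C$ operations. Apply Theorem~\ref{t:main} with $f=g=0$, $H=p=1$, and $\delta=c2^{-\ell}$ to the vectors $e=\frac12(e_i\pm e_k)$, and polarize.
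\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:mean}]
Let $\Pi_H$ be the $L^2$ projection onto piecewise constants. Replacing $f$ by $\Pi_Hf$ changes $\uu$ by $O(H\|f\|)$ in $V$, so we may assume $f=\Pi_Hf$. Apply Theorem~\ref{t:main} with $p=1$, $\delta=H$, and piecewise constant $g$. By Lemma~\ref{l:wick}, $\widehat Q_1$ is bilinear in $(f,g)$. Hence $\widehat Q_1=\int_Du_Hg\,dx$ for a piecewise constant $u_H$ that does not depend on $g$. The error bound for all $g$ gives $\|u_H-\Pi_H\E[\uu]\|\le H\|f\|$.

The sequence of operations is independent of the values of $g$. By the theorem of Baur and Strassen \cite{BS}, all partial derivatives of the output of such a program can be computed at a constant multiple of its cost. The derivatives with respect to the values of $g$ are the values of $H^du_H$.

Finally, $\|\E[\uu]-\Pi_H\E[\uu]\|\lesssim H\|f\|$ by the Poincar\'e inequality. The last claim follows from $\E[\|\uu-v\|^2]=\E[\|\uu-\E[\uu]\|^2]+\|\E[\uu]-v\|^2$ for deterministic $v$.
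\end{proof}

\subsection{Proof of the lower bound}

We encode a 3-SAT formula in two stationary media whose mean outputs agree if the formula is unsatisfiable. The hardness of constraint problems on grids, with the exponent $1-1/d$, is known \cite{MS}. The additional task is to show that the solution of the differential equation detects a satisfying assignment within few digits.

\subsubsection{A nondegenerate mixed difference}

Let $L\ge4$ be a power of two, $\G=\{0,\dots,L-1\}^d$, and $k=L^d$. For $z\in\G$ let $\square_z=(z+(0,1)^d)/L$. For signs $\varsigma\in\{\pm1\}^\G$ and small $a,t$, let $Q(a,t,\varsigma)$ be the output for $f=g=1$, $e=0$, and the deterministic coefficient
\begin{equation*}
 1+a\mathbf 1_{\{x_1<1/4\}}+t\sum_{z\in\G}\varsigma_z\mathbf 1_{\square_z}.
\end{equation*}
Define
\begin{equation*}
 \varphi(a,t)=2^{-k}\sum_{\varsigma}\Bigl(\prod_{z\in\G}\varsigma_z\Bigr)Q(a,t,\varsigma).
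\end{equation*}

\begin{lemma}\label{l:nondegenerate}
There are a rational $\rho\in(0,\frac14]$ and an integer $C_4$, depending only on $d$, with the following property. For $P=C_4k\log_2k$, we have $|\varphi(a,t)|>500^{-P}$ for some $a,t\in\{0,\rho/P,2\rho/P,\dots,\rho\}$.
\end{lemma}

\begin{proof}
Give $V$ the scalar product $\langle v,w\rangle=\int_D\nabla v\cdot\nabla w\,dx$. Let $S$ and $S_z$ be the self-adjoint operators on $V$ that represent the same integral over $D\cap\{x_1<\frac14\}$ and over $\square_z$. Let $w\in V$ solve $-\Delta w=1$. Then
\begin{equation*}
 Q(a,t,\varsigma)=\Bigl\langle\Bigl(I+aS+t\sum_z\varsigma_zS_z\Bigr)^{-1}w,w\Bigr\rangle,
\end{equation*}
and $\sum_z\varsigma_zS_z$ has operator norm at most one. We continue this expression to complex $a,t$.

\emph{An isolated eigenvalue.} Expand in the functions $\prod_{i\ge2}\sin(\pi h_ix_i)$ with $h\in\{1,2,\dots\}^{d-1}$, and put $\mu=\pi|h|$. Each mode is invariant under $S$. Functions supported in $\{x_1\le\frac14\}$ or in $\{x_1\ge\frac14\}$ are eigenfunctions with eigenvalue $1$ or $0$. Within a mode, their orthogonal complement is spanned by the profile that equals $\sinh(\mu x_1)/\sinh(\mu/4)$ on the left and $\sinh(\mu(1-x_1))/\sinh(3\mu/4)$ on the right. Its eigenvalue is
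\begin{equation*}
 \frac{\coth(\mu/4)}{\coth(\mu/4)+\coth(3\mu/4)}=\frac12+\frac1{4\cosh(\mu/2)} .
\end{equation*}
So $h=(1,\dots,1)$ gives a simple isolated eigenvalue $s_0$ of $S$, with a positive normalized eigenfunction $v_0$. We have $\langle v_0,w\rangle=\int_Dv_0\,dx>0$. Moreover $|\partial_1v_0|\gtrsim\prod_{i\ge2}\sin(\pi x_i)$, and hence $\langle S_zv_0,v_0\rangle\gtrsim k^{-3}$ for all $z$.

\emph{A lower bound at complex parameters.} The singularities of $R(a)=(I+aS)^{-1}$ lie in $(-\infty,-1]$. One of them is an isolated simple pole at $a_0=-1/s_0$, with residue $s_0^{-1}\langle\cdot,v_0\rangle v_0$. Let $\Sigma$ be a small circle around $a_0$. Choose a connected open set $\mathcal O\subset\mathbb C$ that contains $\Sigma$ and $0$ and on which $R$ is bounded. By the Neumann series, there is $t_0>0$ such that $\varphi$ is holomorphic and bounded by $C$ on $\mathcal O\times\{|t|<2t_0\}$. These choices and bounds are independent of $L$.

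The average over $\varsigma$ retains only the terms of the series in which every $S_z$ occurs an odd number of times. The coefficient of $t^k$ in $\varphi$ is therefore
\begin{equation*}
 (-1)^k\sum_{(z_1,\dots,z_k)}\langle R(a)S_{z_1}R(a)\cdots S_{z_k}R(a)w,w\rangle,
\end{equation*}
where the sum runs over all orderings of $\G$. Every ordering has the same Laurent coefficient of $(a-a_0)^{-k-1}$. The total coefficient has modulus
\begin{equation*}
 k!\,s_0^{-k-1}\langle v_0,w\rangle^2\prod_{z\in\G}\langle S_zv_0,v_0\rangle\ge k^{-Ck}.
\end{equation*}
Cauchy's formula now gives
\begin{equation}\label{e:complex}
 \max\{|\varphi(a,t)|:a\in\Sigma,\ |t|=t_0\}\ge k^{-Ck}.
\end{equation}

\emph{Return to real parameters.} Choose a rational $\rho\le\frac14$ such that $\{|a|,|t|\le100\rho\}$ lies in the domain above. Let $\psi$ be holomorphic near the disc $\{|z|\le100\rho\}$ and bounded by $C$ on it. Interpolate $\psi$ at the points $i\rho/P$, $0\le i\le P$. For $|z|\le\rho$, the moduli of the Lagrange basis polynomials add up to at most $(4P)^P/P!\le11^P$. Hermite's formula bounds the remainder by $C(2/99)^P$. Thus
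\begin{equation*}
 |\psi(z)|\le11^P\max_i|\psi(i\rho/P)|+C\,49^{-P}\qquad(|z|\le\rho).
\end{equation*}
Suppose that $|\varphi|\le500^{-P}$ at all grid points. Using this inequality in each variable, we obtain $|\varphi|\lesssim4^{-P}$ for $|a|,|t|\le\rho$. The two-constants theorem, applied first in $a$ and then in $t$, gives $|\varphi|\lesssim\exp(-cP)$ on $\Sigma\times\{|t|=t_0\}$. For large $C_4$ this contradicts \eqref{e:complex}.
\end{proof}

\subsubsection{The proof of Theorem~\ref{t:lower}}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Take a formula with $m_0$ clauses of three literals each.

\emph{Local constraints.} Let $L'$ be minimal with $(L')^{d-1}\ge3m_0$. Place the occurrences of the literals, padded by dummies, along a Hamiltonian path of the $(d-1)$-dimensional grid of side $L'$. Do this once grouped by clause and once grouped by variable. By \cite{ACG}, every permutation of this grid is a product of at most $(2d-3)L'$ rounds of disjoint transpositions of neighbors, and the rounds can be found in polynomial time. Stack the rounds leading from the first arrangement to the second in the $d$th direction. They fit into $\G$ if $L$ is the least power of two with $L\ge2dL'$.

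Give each vertex one bit, read as the value of the variable located there. Require that the bits follow the transpositions, that each clause is true in the first layer, and that consecutive occurrences of a variable agree in the last layer. Each constraint can be attached to a vertex so that it involves only vertices of $\G$ at maximum-norm distance at most one from it. The constraints can be satisfied if and only if the formula can. Moreover $k=L^d\lesssim m_0^{d/(d-1)}$.

\emph{Two stationary media.} Let $\varepsilon=1/L$. Let $\omega_z=(\mathsf p_z,\mathsf b_z,\chi_z)$ be uniform on $\G\times\{0,1\}\times\{\pm1\}$, an alphabet of $K=4k$ letters. Call $z\in\Z^d$ \emph{valid} if two conditions hold:
\begin{itemize}
\item $\mathsf p_{z+h}=\mathsf p_z+h$ for all $|h|_\infty\le1$ with $\mathsf p_z+h\in\G$;
\item the bits $\mathsf b_{z+h}$, placed at the vertices $\mathsf p_z+h$, satisfy the constraints attached to $\mathsf p_z$.
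\end{itemize}
Fix a Hamiltonian path $y_1,\dots,y_k$ of $\G$ and a sign $\vartheta$. For a valid $z$ with $\mathsf p_z=y_i$, put $z^+=z+y_{i+1}-y_i$ if $i<k$, and
\begin{equation*}
 \varsigma_z=\begin{cases}\vartheta\chi_{z^+},&i=1,\\ \chi_z\chi_{z^+},&1<i<k,\\ \chi_z,&i=k.\end{cases}
\end{equation*}
For $a,t\in[0,\rho]$, let $\A=1+a\mathbf 1_{\{(\mathsf p_z)_1<L/4\}}+t\varsigma_z$ on each valid cell $z$, and $\A=1$ on the others. This is a local rule with $r=1$ and values in $[\frac12,2]$. Write $\E_\vartheta$ for the expectation in this medium.

Let $\mathcal G$ be the event that every $z\in\G$ is valid and has $\mathsf p_z=z$. Its probability is zero if the formula is unsatisfiable, and at least $K^{-k}$ otherwise. We claim that
\begin{equation}\label{e:difference}
 \E_{+}[Q]-\E_{-}[Q]=2\,\mathbb P[\mathcal G]\,\varphi(a,t).
\end{equation}
Condition on all $\mathsf p_z$ and $\mathsf b_z$. On $\mathcal G$, the vector $(\varsigma_z)_{z\in\G}$ is uniform among the sign vectors with product $\vartheta$. This gives the right side of \eqref{e:difference}.

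Now assume that $\mathcal G$ fails. From each valid $z_1\in\G$ with $\mathsf p_{z_1}=y_1$, follow the chain $z_{i+1}=z_i^+$ as long as $i<k$ and $z_i$ is a valid element of $\G$. Along the chain, $\mathsf p_{z_i}=y_i$ and $z_i=y_i+z_1-y_1$, so different chains are disjoint. If a chain contained $k$ valid elements of $\G$, then $\G+z_1-y_1\subseteq\G$. This would force $z_1=y_1$ and imply $\mathcal G$. So each chain ends at some $z_i$ with $i\ge2$ that is invalid or outside $\G$.

Flip $\chi_{z_2},\dots,\chi_{z_i}$ on every chain. A sign $\chi_{z'}$ enters only $\varsigma_{z'}$ and $\varsigma_z$ for a valid $z$ with $z^+=z'$. Such a $z$ is determined by $z'$ and $\mathsf p_{z'}$. Inside $D$, the flips therefore change exactly the signs $\varsigma_{z_1}$, which is also the effect of changing $\vartheta$. The flips preserve the law of $\chi$. Hence the conditional law of $\A|_D$ does not depend on $\vartheta$, and \eqref{e:difference} follows.

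\emph{Decision.} Take $P$ from Lemma~\ref{l:nondegenerate}, and choose $\ell\approx k\log k$ so large that $2^{-\ell}\le\frac14K^{-k}500^{-P}$. Run the assumed machine for $\vartheta=\pm1$ and for all $(P+1)^2$ pairs $(a,t)$ of that lemma. The tables can be written down in polynomial time, and the instances meet the size conditions of the theorem.

If the formula is unsatisfiable, all computed differences are at most $\frac12K^{-k}500^{-P}$ in modulus. Otherwise, by \eqref{e:difference} and Lemma~\ref{l:nondegenerate}, one of them exceeds $K^{-k}500^{-P}$ in modulus. Satisfiability is thus decided in time $\exp(O((k\log k)^\gamma))$. This is $2^{o(m_0)}$, because $k\lesssim m_0^{d/(d-1)}$ and $\gamma<1-1/d$.
\end{proof}

\end{document}
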